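\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[american]{babel}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\NU}[1]{\mathrm{V}(#1)}
\newcommand{\lara}[1]{\langle{#1}\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cen}{\mathrm{C}}
\newcommand{\paug}[2]{\varepsilon_{#1}(#2)}

\begin{document}

\title[Symmetric groups violating the Zassenhaus conjecture]
{Symmetric and alternating groups violating the Zassenhaus conjecture
on torsion units}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that for every $n\geq 48$, the integral group ring of the
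alternating group $A_{n}$ contains a unit of order $6$ and augmentation one
which is not conjugate in $\QQ S_{n}$ to a permutation. Thus the first
Zassenhaus conjecture fails for all but finitely many symmetric and
alternating groups. The same method yields a group $G$ which satisfies the
conjecture while $G\times G$ does not.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

Must a torsion unit of augmentation one in the integral group ring of a
symmetric group be conjugate, in the rational group algebra, to a
permutation? For a finite group $G$, let $\NU{\ZZ G}$ denote the group of
units of augmentation one in $\ZZ G$. The question is an instance of the
conjecture (ZC1) of Zassenhaus (1974), according to which each torsion element
of $\NU{\ZZ G}$ is conjugate in $\QQ G$ to an element of $G$. This is true for
nilpotent groups, by Weiss (1991), and for cyclic-by-abelian groups, by
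Caicedo, Margolis and del R\'{\i}o (2013), but Eisele and Margolis (2018) found
metabelian counterexamples. Their units do not answer our question, since the
elements which carry their partial augmentations generate conjugate cyclic
subgroups, and so have the same cycle type in every permutation representation.

For symmetric and alternating groups, the results in the literature are
positive. The conjecture was verified for $A_{5}$ by Luthar and Passi (1989),
for $S_{5}$ by Luthar and Trama (1991) and for $A_{6}$ by Hertweck (2008b),
and B\"achle and Margolis (2019) answered the weaker prime graph question in
all degrees. The survey of Margolis and del R\'{\i}o (2019), referring to
Problem~14 in Sehgal (1993), lists (ZC1) as open for the alternating groups,
and also (ZC3), its version for arbitrary finite subgroups. In search of a
simple counterexample, Eisele and Margolis (2022) constructed a unit of order
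$15$ for $\mathrm{PSL}(2,16)$ with coefficients in the semilocal ring
$\ZZ_{(3,5)}$, which however has no counterpart over $\ZZ$. We prove the
following.

\begin{theoremA}
Let $n\geq 48$. Then $\NU{\ZZ A_{n}}$ contains a unit of order $6$ whose
partial augmentations at the classes of $S_{n}$ of cycle types
\[ 6^{1}3^{6}2^{9},\qquad 6^{2}3^{4}2^{6},\qquad 6^{3}3^{2}2^{3} \]
(fixed points omitted) are $-1$, $1$ and $1$, respectively. In particular,
{\rm (ZC1)} and {\rm (ZC3)} fail for $A_{n}$ and for $S_{n}$.
\end{theoremA}

We do not claim that $48$ is the least possible degree. The three cycle types
can still be told apart in the classical groups, so that almost simple groups
of Lie type satisfying (ZC1) have bounded rank.

\begin{corollary}\label{C1}
Let $G$ be an almost simple group whose socle is a classical group with natural
module of dimension at least $98$. Then {\rm (ZC1)} fails for a unit of order
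$6$ in $\NU{\ZZ G}$.
\end{corollary}

The method also shows that (ZC1) is not preserved under direct products. This
is Theorem~B in Section~\ref{Sec:prod}.

Our proof shares a feature with the argument by which Hertweck (2007) excluded noncyclic
groups of units of order $p^{2}$ when Sylow $p$-subgroups are cyclic. From the
partial augmentations of a hypothetical group of units, he computed the ranks
of its averaging idempotent in representations induced from linear characters,
and found that they cannot all be integers. We use such ranks in the opposite
direction. For partial augmentations prescribed on an abelian normal subgroup,
nonnegativity of the ranks, taken in suitable centralizers, produces a unit
over the $p$-adic integers for each $p$. If the ranks of the averaging
idempotent are positive, these units can be glued to one over $\ZZ$.

The plan of gluing local bimodules, built from summands of permutation modules,
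and of correcting the result within the centralizer of the unit, is taken from
Eisele and Margolis (2018). The inequalities go back to Cliff and Weiss (2000)
and Margolis and del R\'{\i}o (2018). The construction of Eisele and Margolis
requires, among other things, that the elements carrying the partial
augmentations have the normal subgroup as their centralizer. This is far from
true in the subgroup of $A_{48}$ we shall use, so we prove a criterion without
that restriction.

\section{Ranks of idempotents}\label{Sec:ranks}

The partial augmentation $\paug{g}{w}$ of a group ring element $w$ is the sum
of its coefficients over the conjugacy class of $g$. It does not change when
$w$ is conjugated by a unit. Hence a torsion unit of augmentation one with a
negative partial augmentation violates (ZC1).

Let $K$ be a finite group with an abelian normal subgroup $N$, and let
$N\leq X\leq K$. For $g\in N$, a linear character $\lambda$ of $N$ and a complex
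root of unity $\zeta$, set
\[ \rho_{X}(g;\lambda,\zeta)=
\frac{|\{h\in g^{X}:\lambda(h)=\zeta\}|}{|g^{X}|}. \]
This is a normalized rank. Indeed, let $\chi$ be the character of $X$ induced
from $\lambda$, or any irreducible constituent of it. If $g^{m}=1$ and
$\zeta^{m}=1$, then Clifford's theorem gives
\begin{equation}\label{E1}
\chi\Bigg(\frac{1}{m}\sum_{j=1}^{m}\zeta^{-j}g^{j}\Bigg)
=\chi(1)\,\rho_{X}(g;\lambda,\zeta).
\end{equation}

\begin{proposition}\label{P2}
Let $N$ be an abelian normal subgroup of a finite group $K$. Let
$g_{1},\dotsc,g_{k}$ be elements of $N$ of order $m>1$, and let
$a_{1},\dotsc,a_{k}$ be integers with sum $1$. Suppose that the following hold.
\begin{enumerate}
\item[(a)] For each prime divisor $p$ of $m$, there are a $p$-element $x$ and
$p^{\prime}$-elements $y_{1},\dotsc,y_{k}$ in $N$ with $xy_{i}\in g_{i}^{K}$
such that, with $X=\Cen_{K}(x)$,
\[ R_{p}(\lambda,\zeta):=\sum_{i=1}^{k}a_{i}\,\rho_{X}(y_{i};\lambda,\zeta)
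\geq 0\quad\text{for all $\lambda$ and $\zeta$.} \]
\item[(b)] For one of these primes $p$, every linear character of $N$ has a
$K$-conjugate $\lambda$ with $\lambda(x)=1$ and $R_{p}(\lambda,1)>0$.
\end{enumerate}
Then there is a unit $u$ of order $m$ in $\NU{\ZZ K}$ such that for all $j$, the
partial augmentations of $u^{j}$ are those of $\sum_{i}a_{i}g_{i}^{j}$.
\end{proposition}

We keep these hypotheses for the next two lemmas.

\begin{lemma}\label{L3}
The number $R(\lambda,\zeta)=\sum_{i}a_{i}\,\rho_{K}(g_{i};\lambda,\zeta)$ is
nonnegative for all $\lambda$ and $\zeta$, and it is positive if $\zeta=1$.
\end{lemma}
\begin{proof}
Take $p$ as in (b), and write $\lambda_{h}(g)=\lambda(g^{h})$ for $h\in K$ and
$g\in N$. For $s\in X$ we have
$\lambda((xy_{i})^{sh})=\lambda_{h}(x)\lambda_{h}(y_{i}^{s})$. Counting the
pairs $(s,h)$ for which this equals $\zeta$, we get
\[ R(\lambda,\zeta)=\frac{1}{|K|}\sum_{h\in K}
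R_{p}\big(\lambda_{h},\zeta\lambda_{h}(x)^{-1}\big). \]
All terms are nonnegative by (a). For $\zeta=1$, one is positive by (b).
\end{proof}

Let $C=\lara{c}$ be cyclic of order $m$. For a commutative ring $\mathcal{O}$
and $w\in\mathcal{O}K$ with $w^{m}=1$, let $(\mathcal{O}K)_{w}$ be
$\mathcal{O}K$ with the action $(c^{j},g)\cdot z=w^{j}zg^{-1}$ of $C\times K$.
The $K$-endomorphisms of this module are the left multiplications. It follows
that every $\mathcal{O}[C\times K]$-module which is free of rank one over
$\mathcal{O}K$ is of this form, and that $(\mathcal{O}K)_{w}$ and
$(\mathcal{O}K)_{w^{\prime}}$ are isomorphic if and only if $w$ and
$w^{\prime}$ are conjugate by a unit of $\mathcal{O}K$. The trace of
$(c^{j},g)$ on $(\mathcal{O}K)_{w}$ is $|\Cen_{K}(g)|\,\paug{g}{w^{j}}$. Set
\[ L_{+}=\bigoplus_{a_{i}>0}(\ZZ K)_{g_{i}}^{\oplus a_{i}},\qquad
L_{-}=\bigoplus_{a_{i}<0}(\ZZ K)_{g_{i}}^{\oplus|a_{i}|}. \]
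We write $\ZZ_{p}$ for the $p$-adic integers.

\begin{lemma}\label{L4}
For every prime $p$, the module $\ZZ_{p}\otimes L_{-}$ is isomorphic to a direct
summand of $\ZZ_{p}\otimes L_{+}$.
\end{lemma}
\begin{proof}
If $p$ divides $m$, take $x$, $y_{i}$ and $X$ from (a). Otherwise take $x=1$,
$y_{i}=g_{i}$ and $X=K$; then the inequalities in (a) hold by Lemma~\ref{L3}.
Write $c=c_{p}d$, with $c_{p}$ the $p$-part of $c$, and set
$H=\lara{d}\times X$. Let $P_{i}$ be $\ZZ_{p}X$ with the action
$(d^{j},s)\cdot z=y_{i}^{j}zs^{-1}$ of $H$. This is the permutation module on
the cosets of the $p^{\prime}$-subgroup $\lara{(d,y_{i})}$, so it is projective.
Form $P_{+}$ and $P_{-}$ from the $P_{i}$ in the same way as $L_{+}$ and
$L_{-}$.

Let $S$ be a simple $\overline{\FF}_{p}H$-module. We identify
$\overline{\FF}_{p}^{\times}$ with the group of complex roots of unity of order
prime to $p$. The element $d$ acts on $S$ as a scalar $\zeta^{-1}$, so $S$ is
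simple for $X$. By Clifford's theorem, its restriction to $N$ is the direct sum
of the $X$-conjugates of some linear character $\lambda$, with equal
multiplicities. By Frobenius reciprocity, $\mathrm{Hom}_{H}(P_{i},S)$ is the
space of fixed points of $(d,y_{i})$ on $S$, which is the $\zeta$-eigenspace of
$y_{i}$. Its dimension is $\rho_{X}(y_{i};\lambda,\zeta)\dim S$. Therefore
\[ \dim\mathrm{Hom}_{H}(P_{+},S)-\dim\mathrm{Hom}_{H}(P_{-},S)
=R_{p}(\lambda,\zeta)\dim S\geq 0. \]
Each indecomposable projective $\ZZ_{p}H$-module maps nontrivially to some such
$S$, and is the only one that maps nontrivially to this $S$. So it occurs in
$P_{+}$ at least as often as in $P_{-}$, and $P_{-}$ is isomorphic to a direct
summand of $P_{+}$.

The element $x$ is central in $X$ and has the same order as $c_{p}$. Hence every
$H$-module becomes a module for $C\times X$, compatibly with homomorphisms, if
we let $c_{p}$ act as $(1,x^{-1})$ does. This turns $P_{i}$ into
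$(\ZZ_{p}X)_{xy_{i}}$. Induction to $C\times K$ gives $(\ZZ_{p}K)_{xy_{i}}$,
which is isomorphic to $(\ZZ_{p}K)_{g_{i}}$, and the lemma follows.
\end{proof}

We need two classical facts. First, the reduced norm of a central simple
algebra over a $p$-adic field is surjective, see \S33 in Reiner (1975). Second,
let $B$ be a finite-dimensional semisimple $\QQ$-algebra none of whose simple
components is a division ring, and let $\mathrm{SL}_{1}$ denote the group of
elements of reduced norm one. Then $\mathrm{SL}_{1}(B)$ is dense in the
restricted product of the groups $\mathrm{SL}_{1}(\QQ_{p}\otimes B)$, taken over
all primes $p$. This is a case of strong approximation, Theorem~7.12 in
Platonov and Rapinchuk (1994).

\begin{proof}[Proof of Proposition~\ref{P2}]
Since $\sum_{i}a_{i}=1$, the Krull--Schmidt theorem shows that a complement to
the summand in Lemma~\ref{L4} is free of rank one over $\ZZ_{p}K$. So it is
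isomorphic to $(\ZZ_{p}K)_{u_{p}}$ for some $u_{p}\in\ZZ_{p}K$. The lemma also
implies that each simple $\QQ[C\times K]$-module occurs in $\QQ\otimes L_{+}$
at least as often as in $\QQ\otimes L_{-}$. Thus there is $v\in\QQ K$ with
$v^{m}=1$ and
\[ \QQ\otimes L_{+}\cong(\QQ\otimes L_{-})\oplus(\QQ K)_{v}. \]
Comparison of traces shows that $v^{j}$ has the partial augmentations of
$\sum_{i}a_{i}g_{i}^{j}$. In particular, $v$ has augmentation one, and it has
order $m$ since $\paug{1}{v^{j}}=0$ for $0<j<m$. It remains to conjugate $v$
into $\ZZ K$.

By cancellation, $(\QQ_{p}K)_{v}\cong(\QQ_{p}K)_{u_{p}}$. So there are units
$\alpha_{p}$ of $\QQ_{p}K$ with
\begin{equation}\label{E2}
\alpha_{p}^{-1}v\alpha_{p}\in\ZZ_{p}K.
\end{equation}
For almost all $p$ we have $v\in\ZZ_{p}K$, and then we take $\alpha_{p}=1$. Any
of the other $\alpha_{p}$ may be multiplied from the left by a unit commuting
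with $v$.

Consider the idempotent $e=\frac{1}{m}\sum_{j=1}^{m}v^{j}$, which satisfies
$ve=ev=e$. Let $\chi$ be an irreducible character of $K$, lying over the linear
character $\lambda$ of $N$. By \eqref{E1} and Lemma~\ref{L3},
\[ \chi(e)=\chi(1)R(\lambda,1)>0. \]
So $e$ has nonzero image in each simple component of $\QQ K$, and of
$\QQ_{p}K$. Write $\QQ K=B_{0}\times B$, where $B_{0}$ is the product of those
simple components which are division rings. In $B_{0}$, the image of $e$ is $1$,
hence so is that of $v$, and we can assume the same for all $\alpha_{p}$. Let
$E$ be a simple component of $\QQ_{p}\otimes B$, and let $f$ be the image of $e$
in $E$. For a unit $b$ of $fEf$, the unit $b+1-f$ of $E$ commutes with the image
of $v$, and its reduced norm is the reduced norm of $b$ in $fEf$. As $f\neq 0$,
this can be any nonzero element of the center of $E$. Hence we can assume that
each $\alpha_{p}$ lies in $1\times\mathrm{SL}_{1}(\QQ_{p}\otimes B)$.

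In the restricted product of these groups, the elements all of whose
$p$-components are units of $\ZZ_{p}K$ form an open subgroup. By strong
approximation, there is $\gamma\in 1\times\mathrm{SL}_{1}(B)$ such that
$\alpha_{p}^{-1}\gamma$ is a unit of $\ZZ_{p}K$ for every $p$. By \eqref{E2},
$u=\gamma^{-1}v\gamma$ lies in $\ZZ_{p}K$ for every $p$, and so in $\ZZ K$.
\end{proof}

In our applications, all ranks belonging to $\lambda$ are governed by a single
number.

\begin{lemma}\label{L5}
With the notation of {\rm (a)}, suppose that the $y_{i}$ have prime order $q$,
and that each $y_{i}$ is conjugate in $X$ to all generators of $\lara{y_{i}}$.
Let $\mu_{i}$ be the mean value of $\lambda$ on $y_{i}^{X}$, and set
$\mu=\sum_{i}a_{i}\mu_{i}$. Then $R_{p}(\lambda,\zeta)\geq 0$ for all $\zeta$ if
and only if
\begin{equation}\label{E3}
-\frac{1}{q-1}\leq\mu\leq 1,
\end{equation}
and $R_{p}(\lambda,1)>0$ if and only if $\mu>-1/(q-1)$.
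\end{lemma}
\begin{proof}
On $y_{i}^{X}$, the values of $\lambda$ are $q$-th roots of unity, and the
primitive ones occur equally often. So $1$ occurs with frequency
$(1+(q-1)\mu_{i})/q$, and each of the others with frequency $(1-\mu_{i})/q$.
Now multiply by $a_{i}$ and add.
\end{proof}

\section{Direct products}\label{Sec:prod}

Whether (ZC1) holds for a direct product if it holds for the factors was
recorded as unknown by Bovdi, H\"ofert and Kimmerle (2004). Positive answers in
special cases were given by Hertweck (2008a) and by B\"achle, Kimmerle and
Serrano (2020). A variant of the groups of Eisele and Margolis (2018) shows that
the answer is negative in general.

\begin{theoremB}
Let $M$ be the additive group of $\FF_{625}\times\FF_{49}$, and let $A$ consist
of the pairs in $\FF_{625}^{\times}\times\FF_{49}^{\times}$ whose entries are
both squares or both nonsquares, acting on $M$ by multiplication. Then
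{\rm (ZC1)} holds for $G=M\rtimes A$, but fails for $G\times G$.
\end{theoremB}

For the positive part, we quote three results on a torsion unit $u$ in
$\NU{\ZZ G}$, valid for any finite group $G$.
\begin{enumerate}
\item[(i)] If all powers of $u$ have nonnegative partial augmentations, then $u$
is conjugate in $\QQ G$ to an element of $G$. This is Theorem~2.5 in Marciniak,
Ritter, Sehgal and Weiss (1987).
\item[(ii)] If $G$ has a normal Sylow $p$-subgroup, then the $p$-part of $u$ is
conjugate in $\ZZ_{p}G$ to an element $x_{p}$ of $G$, and $\paug{g}{u}=0$ unless
the $p$-part of $g$ is conjugate to $x_{p}$. This is due to Hertweck, see
Theorem~2.2 and Proposition~2.3 in B\"achle, Kimmerle and Serrano (2020).
\item[(iii)] Suppose that $u$ maps to $1$ in $\ZZ[G/M]$, for an abelian normal
subgroup $M$. Let $p$ be a prime, and let $U$ be a subgroup of the Hall
$p^{\prime}$-subgroup $M_{p^{\prime}}$ with $M_{p^{\prime}}/U$ cyclic. Then
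$\sum_{g\in xU}|\Cen_{G}(g)|\,\paug{g}{u}\geq 0$ for all $x\in M$. These are the
Cliff--Weiss inequalities of Margolis and del R\'{\i}o (2018).
\end{enumerate}

\begin{proof}[Proof of Theorem~B]
The order of $A$ is prime to $35$, and $A$ is transitive on the nonzero elements
of either field. The elements of order $35$ in $M$ have centralizer $M$. They
form two classes of $G$, according to whether or not their two entries have the
same quadratic character. Let $h_{1}$ and $h_{2}$ be representatives. Note that
in both fields, the elements of the prime field are squares.

Let $u$ be a torsion unit in $\NU{\ZZ G}$, and take $x_{5}$ and $x_{7}$ from
(ii). Since $G/M$ is abelian, $u$ maps to a group element in $\ZZ[G/M]$, by
Higman's theorem. So the partial augmentations of $u$ at the classes within a
coset of $M$ add up to $0$ or $1$. By the Schur--Zassenhaus theorem, each class
of $G$ contains an element $ha$ with $h\in M$ and $a\in\Cen_{A}(h)$. Suppose
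that $\paug{ha}{u}\neq 0$.

If $x_{5}=1$ or $x_{7}=1$, then conjugating by $A$ we can assume that
$h=x_{5}x_{7}$. So each coset of $M$ contains at most one class with nonzero
partial augmentation, and $\paug{ha}{u}=1$. Otherwise, $h$ has order $35$ and
$a=1$, and it follows that $u$ maps to $1$ in $\ZZ[G/M]$. Apply (iii) with
$p=5$, with $x$ the $5$-part of $h$, and with $U$ generated by its $7$-part. We
have $\paug{x}{u}=0$, and the six other elements of $xU$ are conjugate to $h$.
Hence $\paug{h}{u}\geq 0$. As $u$ was arbitrary, (ZC1) holds for $G$ by (i).

Now we apply Proposition~\ref{P2} to $K=G\times G$ and $N=M\times M$, with the
elements $(h_{1},h_{2})$, $(h_{2},h_{1})$, $(h_{2},h_{2})$ and the coefficients
$1$, $1$, $-1$. Let $\{p,q\}=\{5,7\}$, and let $F$ be the one of our two fields
which has characteristic $q$. Its order is $r^{2}$, with $r=25$ or $r=7$. Let
$x$ be any $p$-element of $N$ with both components nontrivial. Each of our three
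elements has a conjugate $xy_{i}$ with $y_{i}\in F\times F$. The group $X$ acts
on $F\times F$ as the group of all pairs of nonzero squares, so Lemma~\ref{L5}
applies.

The quadratic Gauss sums of $F$ have absolute value $r$. Hence the mean value of
a nontrivial additive character on the nonzero squares, or on the nonsquares,
has absolute value at most $(r+1)/(r^{2}-1)=1/(r-1)$. If $\lambda$ is nontrivial
on both copies of $F$, then $|\mu|\leq 3/(r-1)^{2}\leq 1/(r-1)$. If it is
nontrivial on just one copy, then two of the three terms of $\mu$ cancel, and
again $|\mu|\leq 1/(r-1)$. If it is trivial on both, then $\mu=1$. Since
$r\geq q$, this proves (a).

For $p=7$ we have $r>q$, so $R_{7}(\lambda,1)>0$ for all $\lambda$. Every
additive character of $\FF_{49}$ has a nonzero kernel, so by the transitivity of
$A$, every linear character of $N$ has a conjugate which is trivial on $x$. This
proves (b). We obtain a unit of order $35$ with partial augmentation $-1$ at
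$(h_{2},h_{2})$.
\end{proof}

\section{Proof of Theorem~A}\label{Sec:proof}

Let $T=(\ZZ/6\ZZ)^{8}$ act by translations on the disjoint union of eight copies
of $\ZZ/6\ZZ$. Let $W$ be the group of signed permutations of degree $8$, which
acts by permuting the copies and multiplying them by $\pm 1$. Then
$TW\leq S_{48}$, and we set
\[ K=TW\cap A_{48},\qquad N=T\cap A_{48}. \]
Thus $N$ consists of the vectors with even sum. Since $T$ contains odd
permutations, $TK=TW$. So $K$ acts on $N$ through all signed permutations of the
coordinates.

For $i=1,2,3$, let $g_{i}$ be a vector in which $5$ and $0$ each occur $i$ times,
and $2$ and $3$ each occur $4-i$ times. It lies in $N$, has order $6$, and its
cycle type is
\begin{equation}\label{E4}
6^{i}\,3^{8-2i}\,2^{12-3i}\,1^{6i}.
\end{equation}
These are the types in the theorem. As $K\leq A_{n}$ for $n\geq 48$, it suffices
to verify the hypotheses of Proposition~\ref{P2} for
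$(a_{1},a_{2},a_{3})=(-1,1,1)$.

Let $\{p,q\}=\{2,3\}$. The vector $x=(q,q,q,q,0,0,0,0)$ has order $p$. Let
$y_{i}$ have the entry $p$ in $i$ of the first four places and in $4-i$ of the
last four, and $0$ elsewhere. These vectors lie in $N$, and $x+y_{i}$ is a
rearrangement of $g_{i}$. The group $X=\Cen_{K}(x)$ preserves both halves of the
set of places, and permutes them arbitrarily and independently. For $p=2$ it
also induces all sign changes, while for $p=3$ sign changes fix $y_{i}$. In
either case, $y_{i}^{X}$ is the set of all vectors in $pT\cong\FF_{q}^{8}$ with
$i$ nonzero entries in the first half and $4-i$ in the second. In particular,
Lemma~\ref{L5} applies.

Let $\lambda$ be a linear character of $N$. Extend it to $T$, with components
$\lambda_{1},\dotsc,\lambda_{8}$, and suppose that $\lambda_{j}(p)\neq 1$ for
exactly $s$ places $j$ in the first half and $t$ places in the second. A
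nontrivial character of $\FF_{q}$ has mean value $-1/(q-1)$ on the nonzero
elements. So the mean value of $\lambda$ on $y_{i}^{X}$ is $f_{i}(s)f_{4-i}(t)$,
where
\[ f_{i}(s)=\binom{4}{i}^{-1}\sum_{l=0}^{i}\binom{s}{l}\binom{4-s}{i-l}
\Big(\frac{-1}{q-1}\Big)^{l}. \]
The number $\mu$ of Lemma~\ref{L5} is therefore
\[ \mu(s,t)=-f_{1}(s)f_{3}(t)+f_{2}(s)f_{2}(t)+f_{3}(s)f_{1}(t). \]
The values we need are as follows.
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{c|rrrrr|rrrrr}
 & \multicolumn{5}{c|}{q=2} & \multicolumn{5}{c}{q=3}\\
s & 0 & 1 & 2 & 3 & 4 & 0 & 1 & 2 & 3 & 4\\ \hline
f_{1}(s) & 1 & \frac12 & 0 & -\frac12 & -1
 & 1 & \frac58 & \frac14 & -\frac18 & -\frac12\\
f_{2}(s) & 1 & 0 & -\frac13 & 0 & 1
 & 1 & \frac14 & -\frac18 & -\frac18 & \frac14\\
f_{3}(s) & 1 & -\frac12 & 0 & \frac12 & -1
 & 1 & -\frac18 & -\frac18 & \frac{5}{32} & -\frac18\\ \hline
\mu(s,0) & 1 & -1 & -\frac13 & 1 & 1
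 & 1 & -\frac12 & -\frac12 & \frac{5}{32} & \frac58\\
\mu(0,s) & 1 & 1 & -\frac13 & -1 & 1
 & 1 & 1 & \frac14 & -\frac{13}{32} & -\frac18
\end{array} \]

Let $q=2$, so that \eqref{E3} reads $|\mu|\leq 1$. Since $\mu(s,4)=\mu(0,s)$ and
$\mu(4,t)=\mu(t,0)$, the table covers all cases except $1\leq s,t\leq 3$. For
these, $|\mu(s,t)|\leq\frac14+\frac19+\frac14<1$.

Let $q=3$, so that \eqref{E3} reads $-\frac12\leq\mu\leq 1$. The table covers
the cases with $st=0$, and otherwise
\[ |\mu(s,t)|\leq 2\cdot\frac58\cdot\frac{5}{32}+\frac{1}{16}
=\frac{33}{128}<\frac12. \]
This proves (a). It also shows that $R_{2}(\lambda,1)>0$ whenever $t>0$ or
$s=t=0$.

We verify (b) for $p=2$. Given $\lambda$, set one place $j$ aside, choosing it
with $\lambda_{j}(2)\neq 1$ if this is possible. Among the other seven places
$l$, there are four at which the signs $\lambda_{l}(3)$ agree. Passing to a
conjugate of $\lambda$, we can assume that these four make up the first half.
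Then $\lambda(x)=1$, and either $t>0$ or $s=t=0$. So (b) holds, and Theorem~A is
proved.

\begin{proof}[Proof of Corollary~\ref{C1}]
Let $S$ be the socle of $G$, with natural module $V$, and let $P$ be the
permutation module of degree $48$ for $A_{48}$. If $V$ carries a form, its Witt
index is at least $48$. So we can let $A_{48}$ act on $V$, preserving the form,
as the sum of $P$, its dual $P^{\ast}\cong P$ and a trivial module, with $P$ and
$P^{\ast}$ totally singular. In the linear case we use the same sum. Since
$A_{48}$ is nonabelian simple, this embeds it into $S$.

Each cycle of a permutation contributes at most one dimension to any eigenspace
on $P$, and exactly one to the fixed space. By \eqref{E4}, $g_{i}$ has $20+2i$
cycles. So the largest dimension of an eigenspace of $g_{i}$ on $V$ is
$\dim V-56+4i$. The largest dimension of an eigenspace is invariant under
multiplication by scalars, conjugation by semilinear maps, and passage to the
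inverse transpose. In the dimensions at hand, the last two operations account
for all automorphisms of $S$, see Chapter~2 in Kleidman and Liebeck (1990).
Thus the $g_{i}$ lie in distinct classes of $G$, and the unit constructed in
$\ZZ K$ has partial augmentation $-1$ at the class of $g_{1}$ in $G$.
\end{proof}

If one does not care about the degree, neither the order $6$ nor the values
$-1$, $1$, $1$ play a special role, as our final example shows.

\begin{example}
Let $m>1$ be an integer which is not a prime power, and let $a_{1},\dotsc,a_{k}$
be nonzero integers with sum $1$. Then for all sufficiently large $n$, there is
a unit of order $m$ in $\NU{\ZZ A_{n}}$ whose nonzero partial augmentations at
the classes of $S_{n}$ are exactly $a_{1},\dotsc,a_{k}$.
\end{example}
\begin{proof}
Let $p$ and $q$ be distinct prime divisors of $m$, and let $d$ be a prime larger
than $p$, $q$ and $k$. Choose finite fields $F$ and $F^{\prime}$ of
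characteristic $p$ and $q$, with multiplicative characters $\psi$ and
$\psi^{\prime}$ of order $d$. These fields can be taken arbitrarily large, and
the characters are trivial on the prime fields. Set $N=F\times F^{\prime}$ and
$K=N\rtimes A$, where $A$ consists of the pairs $(b,b^{\prime})$ of nonzero
elements with $\psi(b)=\psi^{\prime}(b^{\prime})$. The elements of order $pq$ in
$N$ form $d$ classes of $K$, each closed under taking powers prime to $pq$.
Choose $g_{1},\dotsc,g_{k}$ from distinct classes. They generate pairwise
nonconjugate subgroups.

The group $A$ is transitive on the nonzero elements of either field. So for the
prime $p$, we can take for $x$ any nonzero element of $F$, and the classes
$y_{i}^{X}$ are then cosets of the kernel of $\psi^{\prime}$. Expansion into
Gauss sums shows that the mean value of a nontrivial additive character on such
a coset has absolute value at most $d\sqrt{|F^{\prime}|}/(|F^{\prime}|-1)$. Thus
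for large $F^{\prime}$, the number $\mu$ of Lemma~\ref{L5} either equals $1$ or
satisfies $|\mu|<1/(q-1)$. The same holds with the roles of $p$ and $q$
exchanged, which gives (a). Also (b) holds, since every additive character of
$F$ has a nonzero kernel. Let $u\in\NU{\ZZ K}$ be the unit of order $pq$ given
by Proposition~\ref{P2}.

Let $K$ act on the union of a regular orbit and, for each $i$, of $n_{i}$ copies
of $K/\lara{g_{i}}$. The orbits on which $g_{i}$ has fixed points are just the
copies of $K/\lara{g_{i}}$. So we can choose the $n_{i}$ such that the $g_{i}$
have pairwise different numbers of fixed points. Doubling the action makes all
permutations even. Let $z$ be a product of two disjoint $m$-cycles on further
points. Then $uz$ has order $m$ and the partial augmentations of
$\sum_{i}a_{i}g_{i}z$, and the permutations $g_{i}z$ have distinct cycle types.
\end{proof}

\section*{References}

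{\small
\begin{list}{}{
\setlength{\leftmargin}{\parindent}
\setlength{\labelwidth}{\parindent}
\addtolength{\labelwidth}{-\labelsep}}
\item[B\"achle, A., Kimmerle, W., Serrano, M. (2020).]
On the first Zassenhaus conjecture and direct products.
{\it Canad. J. Math.} 72:602--624.
\item[B\"achle, A., Margolis, L. (2019).]
An application of blocks to torsion units in group rings.
{\it Proc. Amer. Math. Soc.} 147:4221--4231.
\item[Bovdi, V., H\"ofert, C., Kimmerle, W. (2004).]
On the first Zassenhaus conjecture for integral group rings.
{\it Publ. Math. Debrecen} 65:291--303.
\item[Caicedo, M., Margolis, L., del R\'{\i}o, \'A. (2013).]
Zassenhaus conjecture for cyclic-by-abelian groups.
{\it J. Lond. Math. Soc. (2)} 88:65--78.
\item[Cliff, G., Weiss, A. (2000).]
Finite groups of matrices over group rings.
{\it Trans. Amer. Math. Soc.} 352:457--475.
\item[Eisele, F., Margolis, L. (2018).]
A counterexample to the first Zassenhaus conjecture.
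{\it Adv. Math.} 339:599--641.
\item[Eisele, F., Margolis, L. (2022).]
Units in blocks of defect 1 and the Zassenhaus conjecture.
E-print \url{arXiv:2212.06634}.
\item[Hertweck, M. (2007).]
Unit groups of integral finite group rings with no noncyclic abelian finite
subgroups. E-print \url{arXiv:0704.0412}.
\item[Hertweck, M. (2008a).]
Torsion units in integral group rings of certain metabelian groups.
{\it Proc. Edinb. Math. Soc. (2)} 51:363--385.
\item[Hertweck, M. (2008b).]
Zassenhaus conjecture for $A_{6}$.
{\it Proc. Indian Acad. Sci. Math. Sci.} 118:189--195.
\item[Kleidman, P., Liebeck, M. (1990).]
{\it The subgroup structure of the finite classical groups.}
Cambridge: Cambridge University Press.
\item[Luthar, I.~S., Passi, I.~B.~S. (1989).]
Zassenhaus conjecture for $A_{5}$.
{\it Proc. Indian Acad. Sci. Math. Sci.} 99:1--5.
\item[Luthar, I.~S., Trama, P. (1991).]
Zassenhaus conjecture for $S_{5}$.
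{\it Comm. Algebra} 19:2353--2362.
\item[Marciniak, Z., Ritter, J., Sehgal, S.~K., Weiss, A. (1987).]
Torsion units in integral group rings of some metabelian groups.~II.
{\it J. Number Theory} 25:340--352.
\item[Margolis, L., del R\'{\i}o, \'A. (2018).]
Cliff--Weiss inequalities and the Zassenhaus conjecture.
{\it J. Algebra} 507:292--319.
\item[Margolis, L., del R\'{\i}o, \'A. (2019).]
Finite subgroups of group rings: a survey.
{\it Adv. Group Theory Appl.} 8:1--37.
\item[Platonov, V., Rapinchuk, A. (1994).]
{\it Algebraic groups and number theory.} Boston: Academic Press.
\item[Reiner, I. (1975).]
{\it Maximal orders.} London: Academic Press.
\item[Sehgal, S.~K. (1993).]
{\it Units in integral group rings.}
Harlow: Longman Scientific \& Technical.
\item[Weiss, A. (1991).]
Torsion units in integral group rings.
{\it J. Reine Angew. Math.} 415:175--187.
\item[Zassenhaus, H. (1974).]
On the torsion units of finite group rings.
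In: {\it Studies in mathematics (in honor of A. Almeida Costa).}
Lisbon: Instituto de Alta Cultura, pp.~119--126.
\end{list}
}

\end{document}
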